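\documentclass[a4paper,11pt,leqno]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainth}{Theorem}
\newtheorem{maincoro}{Corollary}

\theoremstyle{remark}
\newtheorem{ex}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\loc}{{\operatorname{loc}}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Quasiregular ellipticity and finite fundamental group]{Characterization of closed quasiregularly elliptic manifolds with finite fundamental group}
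\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a closed oriented Riemannian $n$-manifold with finite fundamental group admits a non-constant quasiregular mapping from $\R^n$ if and only if the de Rham algebra of its universal cover embeds into the exterior algebra of $\R^n$. The necessity is a theorem of Heikkil\"a and Pankka. We prove the sufficiency, with no formality assumption. The same condition characterizes the existence of a quasiregular mapping into the manifold with an isolated essential singularity.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $N$ be a connected and oriented Riemannian $n$-manifold, $n\ge 2$, and $G$ a domain in $\R^n$. A continuous $f\in W^{1,n}_\loc(G,N)$ is \emph{quasiregular} if, for some $K\ge 1$,
\[
\norm{Df}^n\le KJ_f\quad\text{a.e.}
\]
The manifold $N$ is \emph{quasiregularly elliptic} if there is such a mapping, other than a constant, with $G=\R^n$.

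Our main result decides which closed manifolds with finite fundamental group have this property. We write $\widetilde N$ for the universal cover of $N$, and cohomology has real coefficients.

\begin{mainth}\label{th:main}
Let $N$ be a closed, connected, and oriented Riemannian $n$-manifold, $n\ge2$, with finite fundamental group. Then $N$ is quasiregularly elliptic if and only if there exists an embedding of graded algebras
\[
H^*(\widetilde N)\to{\bigwedge}^*\R^n .
\]
\end{mainth}

The problem goes back to Gromov \cite[p.~200]{Gr1}, who asked whether all closed simply connected manifolds are quasiregularly elliptic. After the work of Bonk and Heinonen \cite{BH}, Prywes \cite{Pr} showed that they are not, and Heikkil\"a and Pankka \cite[Theorem 1.1]{HP} proved that the de Rham algebra of every closed quasiregularly elliptic $n$-manifold embeds into $\bigwedge^*\R^n$. This is the necessity in Theorem \ref{th:main}.

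The sufficiency was known for simply connected $4$-manifolds up to homeomorphism, by constructions of Rickman \cite{Ri} and Piergallini and Zuddas \cite{PZ}. As Manin and Prywes \cite[\S1.3]{MP} point out, few examples were known in higher dimensions, and all known mappings factor through a torus. The closest earlier result concerns Gromov's \emph{elliptic} manifolds \cite[2.41]{Gr2}, that is, those admitting a Lipschitz mapping $f\colon\R^n\to N$ with $\limsup_{r\to\infty}r^{-n}\int_{\B^n(r)}J_f>0$. Berdnikov, Guth, and Manin \cite[Theorems C and C$'$]{BGM} proved that a closed simply connected \emph{formal} $n$-manifold is elliptic exactly when its cohomology embeds into $\bigwedge^*\R^n$.

By the rescaling principle of Okuyama and Pankka \cite[Theorem 2]{OP}, a closed manifold is quasiregularly elliptic if and only if it is the target of a quasiregular mapping of $\B^n\setminus\{0\}$ without a limit at the origin. Thus we have the following.

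\begin{maincoro}
Let $N$ be as in Theorem \ref{th:main}. Every quasiregular mapping $\B^n\setminus\{0\}\to N$ has a limit at the origin if and only if $H^*(\widetilde N)$ does not embed into $\bigwedge^*\R^n$.
\end{maincoro}

The cohomology of a closed elliptic $n$-manifold also embeds into $\bigwedge^*\R^n$ \cite[Theorem 2.3]{BGM}. Hence Theorem \ref{th:main} answers, for finite fundamental groups, a question of Gromov discussed in \cite[\S1.6]{MP}.

\begin{maincoro}
A closed elliptic manifold with finite fundamental group is quasiregularly elliptic.
\end{maincoro}

The next corollary follows from the K\"unneth formula and the injectivity in cohomology of mappings of non-zero degree.

\begin{maincoro}
Among closed simply connected manifolds, quasiregular ellipticity depends only on the real cohomology algebra. It passes to products, and to targets of continuous mappings of non-zero degree.
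\end{maincoro}

Theorem \ref{th:main} follows from two existence theorems. Call a locally finite triangulation $T$ of $\R^n$ \emph{admissible} if its simplices are Euclidean simplices belonging to finitely many similarity classes. A mapping $f\colon\R^n\to N$ is \emph{$T$-Lipschitz} if $\sup_{\sigma\in T}\diam(\sigma)\Lip(f|\sigma)<\infty$. For a cube $S$ which is a subcomplex of $T$, let $\#S$ and $\#\partial S$ be the numbers of top-dimensional simplices in $S$ and $\partial S$. We say that $f$ has \emph{uniformly positive degree} if there is $c_0>0$ such that, for every $\eps>0$, the space $\R^n$ is tiled by such cubes $S$ satisfying
\begin{equation}\label{eq:upd}
\#S\le C(\eps),\qquad \#\partial S\le\eps\,\#S,\qquad \int_Sf^*\vol_N\ge c_0\,\#S .
\end{equation}

\begin{mainth}\label{th:lip}
Let $N$ be a closed, simply connected, and oriented Riemannian $n$-manifold, $n\ge4$, for which $H^*(N)$ embeds into $\bigwedge^*\R^n$. Then there exist an admissible triangulation $T$ and a $T$-Lipschitz mapping $\R^n\to N$ of uniformly positive degree.
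\end{mainth}

\begin{mainth}\label{th:branched}
Let $N$ be a closed, simply connected, and oriented Riemannian $n$-manifold, $n\ge4$. Suppose there exist an admissible triangulation $T$ and a $T$-Lipschitz mapping $\R^n\to N$ of uniformly positive degree. Then there exists a non-constant piecewise linear quasiregular mapping $\R^n\to N$.
\end{mainth}

\begin{proof}[Proof of Theorem \ref{th:main}]
Mappings from $\R^n$ lift to $\widetilde N$, so we may assume that $N$ is simply connected. The necessity is \cite[Theorem 1.1]{HP}. For $n\le3$ the manifold $N$ is a sphere, and hence quasiregularly elliptic. For $n\ge4$ the sufficiency follows from Theorems \ref{th:lip} and \ref{th:branched}.
\end{proof}

A closed manifold receiving a mapping of non-zero degree from a torus is formal \cite{MSZ}, so in general no periodic construction can prove Theorem \ref{th:lip}. We work instead with differential forms, descending from large scales to small ones. The failure of formality is confined to thin walls, which occur at all scales. Each wall is supplied with positive volume in advance, and is later rebuilt from nearly linear pieces and thinner walls. The main point is to do this without accumulating distortion. The scheme is in the spirit of convex integration. It relies on Manin's shadowing principle \cite{Ma} and on the theory of scalable spaces \cite{BM,BGM}; the idea of modelling cells on constant forms is taken from \cite{BGM}. In the proof of Theorem \ref{th:branched} we cancel sheets of opposite orientation, an idea going back to Hopf (see \cite{Ep}), and remove the resulting handles by surgery. Deformation of mappings to branched covers in dimension three is due to Edmonds \cite{Ed}.

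We finish with an example singled out as a test case in \cite[\S1.7]{MP}.

\begin{ex}
Let $N$ be the pull-back of the Hopf fibration $\bS^7\to\bS^4$ under a mapping $\bS^2\times\bS^2\to\bS^4$ of degree one. This $7$-manifold is simply connected and not formal. Its cohomology algebra is that of $(\bS^2\times\bS^5)\#(\bS^2\times\bS^5)$, which is isomorphic to the span of
\[
1,\quad dx_{12},\quad dx_{13},\quad dx_{34567},\quad dx_{24567},\quad dx_{1234567}
\]
in $\bigwedge^*\R^7$. Hence $N$ is quasiregularly elliptic, although it receives no mapping of non-zero degree from a torus.
\end{ex}

\section{Preliminaries}
\label{sec:pre}

In this section and the next, $N$ is as in Theorem \ref{th:lip} and has volume one. We put $H:=H^*(N)$ and fix an embedding $\mu\colon H\to\bigwedge^*\R^n$. After a linear change of coordinates, the class $z$ of $\vol_N$ satisfies $\mu(z)=dx_1\wedge\dots\wedge dx_n$. All constants may depend on $N$ and $\mu$.

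For a compact polyhedron or manifold $X$, let $\Omega(X)$ be the algebra of Whitney's flat forms, that is, bounded forms with bounded differential. We denote the supremum norm by $|\omega|$. Flat forms restrict to subpolyhedra, can be glued along them, pull back under Lipschitz mappings, and compute the cohomology. If $\omega=d\alpha$ and $\alpha$ vanishes on a subpolyhedron $Y$, then $\alpha$ can be chosen so that also $|\alpha|\le C(X,Y)|\omega|$. See \cite{Wh} and \cite[\S2]{BM}.

We use the cochain algebra $(A,D)$ of the minimal Quillen model of $N$; see \cite[\S\S22--24]{FHT}. The Quillen model is a free graded Lie algebra whose generators, or \emph{letters}, correspond to a basis of the reduced homology of $N$. Its differential has no linear part, and its quadratic part is dual to the cup product. The algebra $A$ is free and graded commutative on generators dual to a basis of iterated brackets of letters. If a generator $v$ is dual to a bracket of $p$ letters, corresponding to homology classes of dimensions $k_1,\dots,k_p$, then its \emph{depth}, \emph{weight}, and degree are
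\[
\nu(v)=p-1,\qquad w(v)=k_1+\dots+k_p,\qquad \deg v=w(v)-\nu(v)\ge\nu(v)+2 .
\]
Weights add under multiplication. We need the following properties.
\begin{itemize}
\item[(A1)] The generators of depth zero are closed and form a basis of $H^{>0}$. There is a quasi-isomorphism $m\colon(A,D)\to\Omega(N)$ with $m(z)=\vol_N$.
\item[(A2)] Each $Dv$ is a polynomial in generators of depth less than $\nu(v)$. Moreover $D=\sum_{j\ge0}D^{(j)}$, where $D^{(j)}$ lowers the weight by $j$. Thus $D_t:=\sum_jt^jD^{(j)}$ is a differential for every $t\ge0$.
\item[(A3)] Each $D_t$ descends to the quotient $A_k$ of $A$ by all generators involving a letter of dimension greater than $k$. The homomorphism $(A_k,D_0)\to H/H^{>k}$ killing the generators of positive depth is a quasi-isomorphism. The generators of $A_k$ not belonging to $A_{k-1}$ have degree greater than $k$, except for the basis of $H^k$.
\end{itemize}

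A \emph{$t$-field} on $X$ is a homomorphism $\ph\colon(A,D_t)\to\Omega(X)$ of differential graded algebras. It has \emph{rank at most $k$} if it factors through $A_k$, and it is \emph{plain} if it kills all generators of positive depth. For example, a Lipschitz mapping $g\colon X\to\R^n$ defines a plain $0$-field $g^*\mu$. A \emph{homotopy} is a $t$-field on $X\times[0,1]$. It is \emph{relative to $Y$} if on $Y\times[0,1]$ it is pulled back from $Y$. We always have $\dim X\le n+1$, so only finitely many generators matter. For $s>0$, put
\[
\norm{\ph}_s:=\max_v\bigl(s^{-\nu(v)}|\ph(v)|\bigr)^{1/w(v)},\qquad |\ph-\psi|:=\max_v|\ph(v)-\psi(v)| .
\]
The number $\norm{\ph}_s$ plays the role of a Lipschitz constant at scale $s$. It is non-increasing in $s$, and independent of $s$ if $\ph$ is plain. Pulling back by a $C$-Lipschitz mapping, $C\ge1$, multiplies it by at most $C$.

For $a>0$, set $(\rho_a\ph)(v):=a^{w(v)}\ph(v)$. If $\ph$ is a $t$-field, then $\rho_a\ph$ is an $at$-field and $\norm{\rho_a\ph}_s=a\norm{\ph}_s$. Given a $1$-field $\ph$ on a cube of side $\ell$ and $\Lambda>0$, we \emph{normalize} $\ph$ by pulling it back to the unit cube and applying $\rho_{1/(\Lambda\ell)}$. The result $\hat\ph$ is a $t$-field, and
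\begin{equation}\label{eq:normalize}
t=1/(\Lambda\ell),\qquad\norm{\hat\ph}_\delta=\Lambda^{-1}\norm{\ph}_{\delta\ell}.
\end{equation}
We take $\Lambda=1$ unless otherwise stated.

Fields can be deformed as follows. Let $\ph$ be a $t$-field, and let $\lambda$ assign to each generator $v$ a flat form of degree $\deg v-1$. By induction on the depth, define
\[
\Phi(v):=\ph^u(v)+du\wedge\lambda(v),\quad\text{where}\quad \partial_u\ph^u(v)=d\lambda(v)+\iota_{\partial_u}\Phi(D_tv)
\]
for $u\in[0,1]$, and $\ph^0=\ph$. The form $d\Phi(v)-\Phi(D_tv)$ is closed, has no $du$-component, and vanishes at $u=0$. Hence it vanishes, and $\Phi$ is a homotopy. We say that $\lambda\cdot\ph:=\ph^1$ is obtained from $\ph$ by the \emph{move} $\lambda$. Then
\begin{equation}\label{eq:move}
(\lambda\cdot\ph)(v)=\ph(v)+d\lambda(v)+p_v,
\end{equation}
where $p_v$ is a universal polynomial in $t$ and in the values of $\ph,\lambda,d\lambda$ on generators of smaller depth, and $p_v=0$ if $\lambda=0$ or $\nu(v)=0$. The homotopy is relative to every subpolyhedron on which $\lambda$ vanishes. The \emph{size} of $\lambda$ is $\max_v(|\lambda(v)|+|d\lambda(v)|)$. Since $\lambda$ is subject to no equation, it may be extended and cut off freely.

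\begin{lemma}\label{lem:move}
Let $X$ be a contractible compact polyhedron and $0\le t\le1$. Suppose the given fields below satisfy $\norm{\cdot}_1\le B$. Then, with $C=C(X,B)$, the following hold.
\begin{itemize}
\item[(i)] For $t$-fields $\ph,\psi$ on $X$ there is a move $\lambda$ of size at most $C|\ph-\psi|$ with $\lambda\cdot\ph=\psi$. Moreover, $|\lambda(v)|\le C|\ph(v)-\psi(v)|$ if $\nu(v)=0$, and $\lambda(v)=0$ if $\deg v>\dim X$.
\item[(ii)] For a $0$-field $\ph_0$ on $X$ there is a $t$-field $\ph$, equal to $\ph_0$ in depth zero, with $|\ph-\ph_0|\le Ct$.
\item[(iii)] If $\ph_0$ is a $0$-field on $X$, then each $t$-field $\psi$ on a fixed contractible subpolyhedron $Y$ extends to a $t$-field $\ph$ on $X$ with $|\ph-\ph_0|\le C(t+|\psi-(\ph_0|Y)|)$.
\end{itemize}
These constructions preserve the property of having rank at most $k$.
\end{lemma}

\begin{proof}
For (i), suppose $\lambda$ has been chosen in depths less than $\nu(v)$. Then $\psi(v)-\ph(v)-p_v$ is closed, and we let $\lambda(v)$ be a primitive with a linear bound. For (ii), write $\ph_0=\lambda\cdot0$ by (i), and apply the same move to the zero $t$-field. For (iii), take the field given by (ii), move its restriction to $Y$ to $\psi$ by (i), and extend this move to $X$ by a Lipschitz retraction onto $Y$. The same proofs apply to $A_k$.
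\end{proof}

Each of the algebras $(A_k,D_t)$ splits as $\mathcal M\otimes\bigwedge(W\oplus D_tW)$ with $\mathcal M$ minimal \cite[Theorem 14.9]{FHT}. A field is thus a homomorphism from $\mathcal M$ together with arbitrary forms assigned to a basis of $W$, and the latter can be interpolated linearly. Hence statements on bounded homomorphisms and homotopies pass from minimal models to fields.

Let $\Delta$ be a convex polytope of dimension $d\ge2$. Two $0$-fields of rank at most $k$ on $\Delta$ which agree on $\partial\Delta$ define a field on the sphere $\partial(\Delta\times[0,1])$, and hence a \emph{difference class} in Sullivan's homotopy group $\pi_d(A_k,D_0)$ \cite{Su}. This group is a finite-dimensional vector space, on which $\rho_a$ acts diagonally by positive powers of $a$. The class vanishes if and only if the fields are homotopic relative to $\partial\Delta$ in rank at most $k$.

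\begin{lemma}\label{lem:class}
If both fields satisfy $\norm{\cdot}_1\le B$, then their difference class has norm at most $C(\Delta,B)$. If it vanishes, the homotopy $\Phi$ can be chosen with $\norm{\Phi}_1\le C(\Delta,B)$.
\end{lemma}

\begin{proof}
Treat the generators of $\mathcal M$ in order of increasing degree. Once all generators of lower degree are sent to zero, the image of the next one is a closed form on the sphere. In degrees less than $d$ it is exact, and is removed by a move of bounded size. In degree $d$ the integrals of these forms are the coordinates of the class. If they vanish, further bounded moves lead to the zero field, and we obtain a bounded extension to $\Delta\times[0,1]$.
\end{proof}

We quote two results of quantitative homotopy theory. The first is a case of Manin's shadowing principle \cite[Theorem 4.1]{Ma}; for flat forms see \cite[\S6]{BM}.

\begin{theorem}\label{th:shadow}
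Let $Z$ be a simply connected finite simplicial complex or closed manifold, $m_Z\colon(A_k,D_t)\to\Omega(Z)$ a quasi-isomorphism, and $B\ge1$. There is $C$ with the following property. Let $X$ be any finite simplicial complex of dimension at most $n$ with unit regular simplices, and let $\ph\colon(A_k,D_t)\to\Omega(X)$ be homotopic to zero with $\norm{\ph}_1\le B$. Then there are a null-homotopic $C$-Lipschitz mapping $f\colon X\to Z$ and a homotopy $\Phi$ from $\ph$ to $f^*m_Z$, of rank at most $k$, with $\norm{\Phi}_1\le C$.
\end{theorem}

The second combines \cite[Theorem C]{BGM} and \cite[Theorem A]{BM}.

\begin{theorem}\label{th:scalable}
Let $Z$ be a formal simply connected finite complex whose cohomology algebra embeds into a finite direct sum of algebras $\bigwedge^*\R^{n_i}$. Then there is an algebra homomorphism $H^*(Z)\to\Omega(Z)$ sending each class to a closed form representing it. Moreover, for each finite complex $X$, every null-homotopic $L$-Lipschitz mapping $X\to Z$ has a $C(X,Z)(L+1)$-Lipschitz null-homotopy.
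\end{theorem}

For $k<n$, fix a formal simply connected finite simplicial complex $Z_k$, of dimension at most $k$, whose rational cohomology algebra is that of $N$ truncated above degree $k$. Restricting $\mu$ to the coordinate $k$-planes embeds $H/H^{>k}$ into a sum of copies of $\bigwedge^*\R^k$. Hence Theorem \ref{th:scalable} applies to $Z_k$, and by (A3) we obtain a \emph{plain} quasi-isomorphism
\[
m_k\colon(A_k,D_0)\to\Omega(Z_k).
\]

\section{Proof of Theorem \ref{th:lip}}

We first show that a $0$-field which is bounded at the unit scale can be made bounded at any smaller scale. Fields vanish in dimensions zero and one, so these dimensions need no treatment.

\begin{lemma}\label{lem:refine}
Let $k<n$, and let $\Delta$ be a convex polytope of dimension $d\le n$. There is $C$ with the following property. If $0<\delta\le1$ and $\ph$ is a $0$-field of rank at most $k$ on $\Delta$ with
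\begin{equation}\label{eq:hyp}
\norm{\ph}_1\le1\quad\text{and}\quad\norm{\ph|\partial\Delta}_\delta\le1,
\end{equation}
then there is a homotopy $\Phi$ relative to $\partial\Delta$, of rank at most $k$, from $\ph$ to a field $\ph'$ such that $\norm{\Phi}_1\le C$ and $\norm{\ph'}_\delta\le C$.
\end{lemma}

\begin{proof}
Triangulate $\partial\Delta$ by simplices uniformly bilipschitz to regular simplices of side $\delta$. In the metric with unit simplices, $\rho_{1/\delta}\ph|\partial\Delta$ is bounded, and it is homotopic to zero. Theorem \ref{th:shadow} gives a null-homotopic $C/\delta$-Lipschitz mapping $f\colon\partial\Delta\to Z_k$ and a field on $\partial\Delta\times[0,\delta]$ which joins $\ph|\partial\Delta$ to $\rho_\delta f^*m_k$ and satisfies $\norm{\cdot}_\delta\le C$. By Theorem \ref{th:scalable}, $f$ has a $C/\delta$-Lipschitz extension to $\Delta$. Then $\rho_\delta f^*m_k$ is plain and bounded on $\Delta$. Attaching the collar and reparametrizing, we obtain a field $\ph_1$ on $\Delta$ with $\ph_1=\ph$ on $\partial\Delta$ and $\norm{\ph_1}_\delta\le C$. After precomposing with a fixed Lipschitz mapping which collapses a cube $\Delta'$ in the interior of $\Delta$, we may assume that $\ph_1$ vanishes on $\Delta'$.

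By Lemma \ref{lem:class}, the difference class of $\ph$ and $\ph_1$ is bounded. Choose Lipschitz spheres in $Z_k$ representing a basis $(\zeta_j)$ of $\pi_d(Z_k)\otimes\R=\pi_d(A_k,D_0)$. The mapping
\[
(a_j)\mapsto\sum_j(\rho_{a_j}\zeta_j-\zeta_j)
\]
is a local diffeomorphism at $(1,\dots,1)$, since the derivative of $\rho_a$ at $a=1$ is invertible. Placing dilated pull-backs of $m_k$ in disjoint subcubes of $\Delta'$, we therefore realize all classes near $0$ by uniformly bounded plain fields vanishing on $\partial\Delta'$. One further dilation realizes any given bounded set of classes. Inserting such a field in $\Delta'$, we obtain $\ph'$ with $\norm{\ph'}_\delta\le C$ and with zero difference class. Lemma \ref{lem:class} gives $\Phi$.
\end{proof}

We often use this lemma \emph{cell by cell}. Suppose a complex consists of convex cells of finitely many shapes, $\norm{\ph}_1\le B$, and $\norm{\ph|Y}_\delta\le B$ on a subcomplex $Y$. We apply the lemma to the cells outside $Y$ in order of increasing dimension. After each dimension we extend the homotopy over the higher cells $G$ by fixed retractions $G\times[0,1]\to(G\times\{0\})\cup(\partial G\times[0,1])$; where it is constant on $\partial G$, we keep it constant on $G$. By homogeneity under $\rho_a$, each dimension costs a constant factor. The final field satisfies $\norm{\cdot}_\delta\le CB$, with $C$ independent of $\delta$ and of the number of cells.

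A field on $\Delta$ is \emph{$(\eps,r,C)$-linear} if each point outside a set of relative measure $\eps$ is the center of a ball of radius $r$ in $\Delta$ on which the field equals $g^*\mu$ for a linear mapping $g$ with $\norm{g}\le C$. It is essential in the next lemma that $C$ does not depend on $\eps$.

\begin{lemma}\label{lem:linear}
The constant $C$ in Lemma \ref{lem:refine} can be chosen with the following property. For every $\eps>0$ there is $r=r(\eps)\in(0,1]$ such that, whenever $\delta\le r$, the field $\ph'$ can be taken $(\eps,r,C)$-linear.
\end{lemma}

\begin{proof}
All changes below are homotopies relative to $\partial\Delta$, so the bound on $\Phi$ follows from Lemma \ref{lem:class}. We use induction on $k$. For $k=1$ all fields vanish. Let $k\ge2$. If $d<k$, then $\ph$ has rank at most $k-1$ by (A3), and the claim holds.

Suppose $d=k$. Since $\mu$ is injective, the functional $v\mapsto\int_\Delta\ph(v)$ on $H^k$ is a combination, with bounded coefficients, of evaluations of $\mu(v)$ on the coordinate $k$-planes. Hence, for fixed disjoint cubes $\Delta_I$ in the interior of $\Delta$, one for each such plane, there are bounded linear mappings $g_I\colon\R^k\to\R^n$ with
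\[
\int_\Delta\ph(v)=\sum_I\int_{\Delta_I}g_I^*\mu(v)\quad\text{for all } v\in H^k .
\]
By Lemma \ref{lem:move}(i), a bounded move vanishing on $\partial\Delta$ makes $\ph=g_I^*\mu$ on each $\Delta_I$. This preserves the left-hand side. So each $\ph(v)$, $v\in H^k$, now has integral zero over the connected manifold $\Delta^\circ:=\Delta\setminus\bigcup_I\operatorname{int}\Delta_I$. A bounded move vanishing on $\partial\Delta^\circ$ makes these forms vanish on $\Delta^\circ$. Then $\ph|\Delta^\circ$ has rank at most $k-1$ by (A3), and $\norm{\ph|\partial\Delta^\circ}_\delta\le C$. We apply the induction hypothesis cell by cell to a fixed triangulation of $\Delta^\circ$.

Suppose finally $d>k$. Let $\eps'>0$ be small, and let $\delta\le\eps'$. By Lemma \ref{lem:refine} we may assume $\norm{\ph}_{\eps'}\le\norm{\ph}_\delta\le C$. Apply Theorem \ref{th:shadow} to a triangulation of $\Delta$ of scale $\eps'$, followed by simplicial approximation on a subdivision of bounded complexity. We obtain a simplicial $C/\eps'$-Lipschitz mapping $f\colon\Delta\to Z_k$ and a field on $\Delta\times[0,\eps']$, with $\norm{\cdot}_{\eps'}\le C$, joining $\ph$ to $\rho_{\eps'}f^*m_k$.

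Since $\dim Z_k\le k$, the cases already proved apply cell by cell to $m_k$. Thus there is $r'=r'(\eps')$ such that, if $\delta/\eps'\le r'$, a homotopy with $\norm{\cdot}_1\le C$ joins $m_k$ to a field $m_k'$ which satisfies $\norm{m_k'}_{\delta/\eps'}\le C$ and is $(\eps',r',C)$-linear on every simplex. The field $\psi:=\rho_{\eps'}f^*m_k'$ then satisfies $\norm{\psi}_\delta\le C$. Since $\rho_ag^*\mu=(ag)^*\mu$, it is $(C\eps',r,C)$-linear for some $r=r(\eps')\le\eps'r'$. It is joined to $\ph$ by a field on $\Delta\times[0,2\eps']$ with $\norm{\cdot}_{\eps'}\le C$.

Put $\psi$ on a homothetic copy of $\Delta$ inside $\Delta$, and the restriction of this homotopy to $\partial\Delta\times[0,2\eps']$ on the remaining collar, whose width we take comparable to $\eps'$. Both ends of the collar satisfy $\norm{\cdot}_\delta\le C$. After rescaling by $1/\eps'$, apply Lemma \ref{lem:refine} cell by cell to the collar, with $\delta/\eps'$ in place of $\delta$. The resulting field on $\Delta$ satisfies $\norm{\cdot}_\delta\le C$ and is $(C\eps',r/2,C)$-linear. No constant $C$ depends on $\eps'$, and the claim follows.
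\end{proof}

These results are stable under small changes of $t$.

\begin{lemma}\label{lem:stable}
Let $\Delta=[0,1]^d$, $d\le n$. There is $C$ such that, for all $\delta,\eta\in(0,1]$, there is $\tau>0$ with the following property. Let $t\le\tau$, and let $\ph$ be a $t$-field on $\Delta$ satisfying \eqref{eq:hyp} and $|\ph(z)|\le\tau$. Then a homotopy $\Phi$ relative to $\partial\Delta$, with $\norm{\Phi}_1\le C$, joins $\ph$ to a field $\ph'$ such that
\[
|\ph'-\ph_0'|\le\eta,\qquad\norm{\ph_0'}_\delta\le C
\]
for some $0$-field $\ph_0'$ with $\ph'_0(z)=0$. If $\delta\le r(\eps)$, then $\ph_0'$ can be taken $(\eps,r(\eps),C)$-linear. If $d<n$, then $\Phi(z)=0$.
\end{lemma}

\begin{proof}
Write $\ph=\lambda\cdot0$ by Lemma \ref{lem:move}(i). Replace $\lambda(z)$ by zero and apply the resulting move to the zero $0$-field. By (A3) and \eqref{eq:move}, we get a $0$-field $\ph_0$ of rank at most $n-1$ with $|\ph-\ph_0|\le C\tau$. For small $\tau$, it satisfies \eqref{eq:hyp} with $2$ in place of the bound $1$. Lemma \ref{lem:refine} or \ref{lem:linear} gives a homotopy $\Phi_0$ from $\ph_0$ to $\ph_0'$. Now apply Lemma \ref{lem:move}(iii) to $\Phi_0$ and to the pull-back of $\ph$ to $Y=(\Delta\times\{0\})\cup(\partial\Delta\times[0,1])$. If $d<n$, all the fields involved have rank at most $n-1$.
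\end{proof}

The next lemma turns $g^*\mu$ into a $1$-field and confines the large corrections to thin walls. Put $\theta:=1/(2n)$.

\begin{lemma}\label{lem:walls}
For each $L\ge1$ there is $r_*\ge1$ with the following property. Let $U=[0,r_0]^n$ with $r_0\ge r_*$, and let $g\colon U\to\R^n$ be $L$-Lipschitz. For those $j\ge1$ for which $r_j:=2^{-j}r_0\ge r_*$, put
\[
h_j:=r_j^{1-\theta},\qquad\Pi_j:=\{y\colon y_i\in r_j\Z\text{ for some }i\}.
\]
Let $h(y)$ be the largest of $r_*$ and the numbers $h_j$ with $\dist(y,\Pi_j)\le h_j$. Then there is a $1$-field $\psi$ on $U$, equal to $g^*\mu$ in depth zero, such that $|\psi(v)(y)|\le h(y)^{\nu(v)}$ almost everywhere whenever $\nu(v)\ge1$.
\end{lemma}

\begin{proof}
Write $\nu=\nu(v)\ge1$; only $\nu\le n-2$ matters. Let $P$ be a dyadic subcube of $U$ of side $r_j$, $j\ge0$. By \eqref{eq:normalize} and Lemma \ref{lem:move}(ii), there is a $1$-field $\psi_P$ on $P$, equal to $g^*\mu$ in depth zero, with $|\psi_P(v)|\le Cr_j^{\nu-1}$. If $j\ge1$ and $P'$ is the parent of $P$, then Lemma \ref{lem:move}(i) gives a move $\lambda_P$ from $\psi_{P'}|P$ to $\psi_P$ which vanishes in depth zero and satisfies
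\[
|\lambda_P(v)|\le Cr_j^{\nu},\qquad|d\lambda_P(v)|\le Cr_j^{\nu-1}.
\]
Let $\lambda_j$ be the move on $U$ which equals $\min\{1,\dist(\cdot,\partial P)/h_j\}\lambda_P$ on each $P$ of side $r_j$. Then $|\lambda_j(v)|\le Cr_j^\nu$ and $|d\lambda_j(v)|\le Cr_j^\nu/h_j$. Let $\psi$ be obtained from $\psi_U$ by applying $\lambda_1,\lambda_2,\dots$ in succession.

Fix $y\in U$. If $\dist(y,\Pi_j)>h_j$ for all $j$, then near $y$ we have $\psi=\psi_P$ for a cube $P$ of side less than $2r_*$. Thus $|\psi(v)|\le C(2r_*)^{\nu-1}\le r_*^\nu$ near $y$, if $r_*$ is large.

Otherwise, let $j$ be the first index with $\dist(y,\Pi_j)\le h_j$. Before the move $\lambda_j$, the field equals some $\psi_{P'}$ of side $r_{j-1}$ near $y$. Normalize with $\ell=h_j$. This divides the norms of $\psi_{P'}(v)$ and $d\lambda_l(v)$ by $h_j^\nu$, and that of $\lambda_l(v)$ by $h_j^{\nu+1}$. Hence $\psi_{P'}(v)$ has normalized norm at most $Cr_j^{\theta\nu-1}\le Cr_j^{-1/2}$. For $l\ge j$, the normalized size of $\lambda_l$ is at most
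\[
Cr_l^\nu/h_l^{\nu+1}=Cr_l^{\theta(\nu+1)-1}\le Cr_l^{-1/2}.
\]
By \eqref{eq:move}, the move $\lambda_l$ changes the normalized field at $y$ by at most $Cr_l^{-1/2}$, as long as its components of positive depth have norm at most one there. Since $\sum_lr_l^{-1/2}\le Cr_*^{-1/2}$, this remains true throughout if $r_*$ is large. Thus $|\psi(v)(y)|\le h_j^\nu$.
\end{proof}

We come to the inductive step. For an integer $M$, the \emph{children} of an $n$-cube $Q$ of side $\ell(Q)$ are its $M^n$ subcubes of side $\ell(Q)/M$. We write $\ph(z)=J_\ph\,dx_1\wedge\dots\wedge dx_n$.

\begin{lemma}\label{lem:step}
For each $B\ge1$ there are $L\ge2$ and an integer $M\ge L^{2n}$ such that the following holds if $c>0$ is small enough and $a_*$ is large enough, depending on $c$. Let $\ph$ be a $1$-field on an $n$-cube $Q$ of side $a\ge a_*$ with
\[
\norm{\ph}_a\le B,\qquad\norm{\ph|\partial Q}_{a/M}\le B,\qquad c\le a^{-n}\int_QJ_\ph\le2nc .
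\]
Then $\ph$ is homotopic relative to $\partial Q$ to a $1$-field $\ph'$ with $\norm{\ph'}_{a/M}\le L$, and the children of $Q$ can be divided into \emph{inner} and \emph{outer} ones as follows.
\begin{itemize}
\item[(a)] The children meeting $\partial Q$ are outer. The mean of $J_{\ph'}$ over each outer child is $cL^n$.
\item[(b)] On each inner child $P$, we have $c/2\le J_{\ph'}\le2ncL^n$ and $\norm{\ph'|P}_{\ell(P)/M}\le L$.
\item[(c)] Call a descendant $P$ of an inner child \emph{rough} if $\ell(P)\ge a_*/(LM)$ and $\norm{\ph'|P}_{\ell(P)/M}>L$. If $P$ is rough or is an outer child, then $J_{\ph'}\ge cL^n$ on the part of the inner children within distance $\sqrt n\,\ell(P)$ of $P$.
\end{itemize}
\end{lemma}

\begin{proof}
Normalize, so that $Q$ is the unit cube and $t=1/a$. A bounded move, non-zero only on $z$ and vanishing on $\partial Q$, makes $J_\ph$ constant, and hence at most $2nc$. We will apply Lemma \ref{lem:stable}, after a fixed dilation, with $\delta=1/M$. It replaces $\ph$ by a field within $\eta$ of an $(\eps,r,C_1)$-linear $0$-field $\ph_0'$ satisfying $\ph_0'(z)=0$ and $\norm{\ph_0'}_{1/M}\le C_1$. Here $C_1\ge1$ depends only on $B$. Put $L:=2C_1$. The remaining parameters are chosen in the order $\eps,M,\eta,c,a_*$.

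\emph{The inner children.} Divide $Q$ into grid cubes of diameter less than $r$. Those on which $\ph_0'=g^*\mu$, with $g$ linear and $\norm{g}\le C_1$, fill $Q$ up to measure $\eps$. In each of them $\det g=0$. Choose a unit vector $\xi\in\ker g$ and positively oriented orthonormal coordinates $y$ in which $\xi=n^{-1/2}(1,\dots,1)$. Pack the grid cube with cubes $U$ of side $s$ parallel to the $y$-axes, at distance at least $\eps s$ from each other and from the boundary of the grid cube. If $s=s(\eps)$ is small, the cubes $U$ fill $Q$ up to measure $C(n)\eps$. Fix $\eps$ with $C(n)\eps\le L^{-n}/8$.

A child is inner if it is contained in some $U$. Fix $M\ge\max\{L^{2n},1/r\}$ so large that the outer children have total measure at most $L^{-n}/4$, and that $4n^{3/2}/(Ms)\le L^{-n}/8$.

\emph{The Jacobian.} Write $U=[0,s]^n$ in its own coordinates, and let $r_j,h_j$ be as in Lemma \ref{lem:walls} with $r_0=as$. Let $E\subset[0,s]$ consist of the points within distance $2\sqrt n/M$ of $\{0,s\}$, and of the points within distance $3\sqrt nMh_j/a$ of $(r_j/a)\Z$ for some $j$ with $h_j\ge a_*/(LM^2)$. The second part has relative measure at most $CM\sum r_j^{-\theta}$, where the sum is over these $j$. This tends to zero as $a_*\to\infty$, uniformly in $a$. Hence $n|E|/s\le L^{-n}/4$ for large $a_*$. On each $U$, put
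\[
J(y):=\kappa+cL^n\sum_{i=1}^n\mathbf 1_E(y_i),
\]
where the constant $\kappa$, common to all $U$, is determined by
\begin{equation}\label{eq:balance}
\int_QJ_\ph=\int_{\text{outer}}cL^n+\int_{\text{inner}}J .
\end{equation}
The terms containing $cL^n$ contribute at most $c/2$ to the right-hand side. Thus $c/2\le\kappa\le4nc$, and $c/2\le J\le2ncL^n$.

We realize $J$ by a small perturbation of $g$. Raising the singular values of $g|\xi^\perp$ to at least $\eta$, we find a linear $g_\eta$ with $g_\eta\xi=0$ and $\norm{g_\eta-g}\le\eta$. Let $(\xi,\xi_2,\dots,\xi_n)$ be a positive orthonormal basis, and choose $e\in\R^n$ with $\det(e,g_\eta\xi_2,\dots,g_\eta\xi_n)=\sqrt n$ and $|e|\le\sqrt n\,\eta^{1-n}$. Define
\[
\tilde g(y):=g_\eta(y)+e\sum_{i=1}^n\int_0^{y_i}\Bigl(\frac{\kappa}{n}+cL^n\mathbf 1_E(u)\Bigr)du .
\]
Since $\partial_\xi\tilde g=n^{-1/2}Je$ and $\partial_{\xi_i}\tilde g-g_\eta\xi_i\in\R e$, we have $\det D\tilde g=J$. Moreover, $\Lip(\tilde g-g)\le\eta+Cc\eta^{1-n}$, so $\tilde g$ is $L$-Lipschitz if $\eta$ and then $c$ are small.

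\emph{The field.} Apply Lemma \ref{lem:walls} to $y\mapsto a\tilde g(y/a)$ on $aU$, and return to the normalized picture. We get a $t$-field $\psi$ on $U$ with $J_\psi=J$ and
\[
|\psi-\ph_0'|\le C\eta',\quad\text{where}\quad\eta':=\eta+c\eta^{1-n}+a_*^{-\theta}.
\]
From here on $C$ may depend on $\eps$ and $M$, but not on $\eta,c,a_*$. By Lemma \ref{lem:move}(i), a move of size $C\eta'$, supported near the cubes $U$, makes our field equal to $\psi$ on each $U$. Now $\ph(z)$ is $O(\eta')$ everywhere.

The complement of the cubes $U$ is connected, so any two outer children are joined by a chain of outer children adjacent along $(n-1)$-faces. By \eqref{eq:balance}, a further move of size $C\eta'$, non-zero only on $z$ and supported in the interior of the union of the outer children, gives each outer child the mean $cL^n$. Let $\ph'$ be the result. Then (a) holds and $|\ph'-\ph_0'|\le C\eta'$. Choose $\eta$, then $c$, and then $a_*$, so that Lemma \ref{lem:stable} applies and $C\eta'\le M^{-n}$. This gives $\norm{\ph'}_{1/M}\le L$.

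We verify (b) and (c) in the original scale. For large $a_*$, the function $h$ of Lemma \ref{lem:walls} is at most $a/M^2$, which gives (b). We may also assume $r_*\le a_*/(LM^2)$. If $P$ is rough, then $h>\ell(P)/M$ somewhere on $P$. So $P$ lies within distance $h_j$ of $\Pi_j$ for some $j$ with $h_j>\ell(P)/M\ge a_*/(LM^2)$. A point of the same cube $aU$ within distance $\sqrt n\,\ell(P)$ of $P$ is then within distance $3\sqrt nMh_j$ of $\Pi_j$. If $P$ is instead an outer child, or a rough cube lying in another $aU'$, then such a point is within distance $2\sqrt n\,a/M$ of $\partial(aU)$. In both cases one of its coordinates lies in $aE$, and $J_{\ph'}\ge cL^n$ there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lip}]
Let $B$ be the constant, depending only on $N$ and $\mu$, which appears in \eqref{eq:faces} below. Fix $L,M,c,a_*$ as in Lemma \ref{lem:step}, with $c$ small and $a_*$ large. On a large cube $Q_0$ we construct a $1$-field $\ph$ together with a finite tree of subcubes. Each cube $Q$ of the tree is \emph{active} or \emph{passive} and carries a number $\Lambda(Q)$. Put
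\[
a(Q):=\Lambda(Q)\ell(Q),\qquad V(Q):=\int_QJ_\ph .
\]
If $a(Q)<a_*$, then $Q$ is a leaf. Otherwise all its children belong to the tree. They have $\Lambda=L\Lambda(Q)$ if $Q$ is active, and $\Lambda=\Lambda(Q)$ if $Q$ is passive. Thus $a$ decreases by a factor between $M/L$ and $M$ in each generation. Two cubes of the same generation are \emph{neighbors} if they intersect. At the moment when a generation is created, its cubes will satisfy the following.
\begin{itemize}
\item[(I1)] $\norm{\ph|Q}_{\ell(Q)}\le\Lambda(Q)$ and $\frac12cL^{-n}\le V(Q)/a(Q)^n\le2nc$.
\item[(I2)] If $Q$ is active, then $V(Q)\ge c\,a(Q)^n$. If $Q$ is passive, then $\norm{\ph|Q}_{\ell(Q)/M}\le\Lambda(Q)$.
\item[(I3)] The values of $\Lambda$ on neighbors differ by a factor at most $L$, and they are equal if one of the neighbors is passive.
\item[(I4)] If $Q$ is not a leaf, then all its neighbors in $Q_0$ belong to the tree.
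\end{itemize}

The root $Q_0$ is active and $\Lambda(Q_0)=1$. The initial field is obtained from $(c^{1/n}\mathrm{id})^*\mu$ by \eqref{eq:normalize} and Lemma \ref{lem:move}(ii). The conditions hold since $c$ is small and $Q_0$ is large. Suppose a generation of side $\ell$ has been created. Call its active cubes which are not leaves \emph{live}.

\emph{Refining the faces.} For a proper face $F$ of a live cube, let $\Lambda_F$ be the minimum of $\Lambda$ over the cubes of this generation containing $F$. Then $\norm{\ph|F}_\ell\le\Lambda_F$ and $\Lambda_F\ell\ge a_*/L$, and $\Lambda_{F'}\le\Lambda_F$ for $F'\subset F$. If $F$ lies in a passive cube, then $\norm{\ph|F}_{\ell/M}\le\Lambda_F$ by (I2) and (I3), and we leave it unchanged. To the other faces $F$ we apply Lemma \ref{lem:stable} cell by cell, with $\delta=1/M$ and $\eta=M^{-n}$, normalizing with a fixed multiple of $\Lambda_F$. This is possible for large $a_*$, since $t\le L/a_*$. The homotopies extend as described after Lemma \ref{lem:refine}, and they change $\ph$ only on live cubes and their active neighbors. We obtain
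\begin{equation}\label{eq:faces}
\norm{\ph|Q}_{\ell}\le B\Lambda(Q),\quad\text{and}\quad\norm{\ph|\partial Q}_{\ell/M}\le B\Lambda(Q)\text{ if $Q$ is live},
\end{equation}
for all $Q$ of this generation. Here $B$ depends only on $N$ and $\mu$, because $\Lambda_F$ increases with $F$ and the constant in Lemma \ref{lem:stable} is independent of $\delta$. The homotopy satisfies $\Phi(z)=0$ over every $(n-1)$-face. By Stokes's theorem, all the numbers $V(Q)$ are unchanged.

\emph{The next generation.} Apply Lemma \ref{lem:step} to each live cube $Q$, after dilating the space by $\Lambda(Q)$. This preserves $V(Q)$. Declare the outer children active and the inner children passive. On passive cubes we do not change the field. A child $P$ of a passive cube is declared active if $\norm{\ph|P}_{\ell(P)/M}>\Lambda(P)$ or if $P$ meets an active cube of its parent's generation. Otherwise it is passive.

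Conditions (I1) and (I2) follow from Lemma \ref{lem:step} and these rules, except for the bound $V(P)\ge c\,a(P)^n$ for an active child $P$ of a passive cube. To prove it, let $Q$ be the last active proper ancestor of $P$. On $P$ the field is still the one produced for $Q$ by Lemma \ref{lem:step}. If $P$ is not rough, it meets an active cube of the preceding generation, which lies in $Q$. Let $P_1$ be the largest active cube containing that cube and strictly contained in $Q$. Then $P_1$ is an outer child of $Q$, or is rough, or in turn meets an active cube of the generation preceding its own. Continuing, we obtain a chain $P=P_0,P_1,\dots,P_j$ of successively intersecting cubes, with sides growing by factors at least $M$, in which $P_j$ is rough or outer. Hence all of $P$ lies within distance $\sqrt n\,\ell(P_j)$ of $P_j$, and Lemma \ref{lem:step}(c) gives the bound.

For (I3), consider two new neighbors. If both parents are active, the ratio of the values of $\Lambda$ is unchanged. If one parent is passive, the parents have equal values, and the new ratio is at most $L$. The neighbors of a passive child of an active cube are its siblings. The neighbors of a passive child of a passive cube have passive parents. This proves (I3). For (I4), let $Q$ be a new cube which is not a leaf, and let $P'$ be the parent of one of its neighbors. Then $P'$ belongs to the tree, and $a(P')\ge(M/L^2)a(Q)\ge a_*$. So $P'$ is not a leaf.

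\emph{The triangulation and the mapping.} The construction ends after finitely many generations, and the leaves tile $Q_0$. By (I4), intersecting leaves differ by at most one generation, and the field on a leaf does not change after the faces of its own generation have been refined. Consider the faces of leaves which are not subdivided by faces of smaller leaves, including the leaves themselves. Coning them from their centers, in order of increasing dimension, gives a triangulation of $Q_0$. The similarity classes of its simplices, and the number of simplices in a leaf, range over finite sets independent of $Q_0$.

By \eqref{eq:faces} and $a(Q)<a_*$, the field $\ph$ is bounded in the metric with unit simplices, independently of $Q_0$. It is homotopic to zero, since $Q_0$ is contractible. Theorem \ref{th:shadow}, applied to $m\colon(A,D)\to\Omega(N)$, gives a mapping $f\colon Q_0\to N$ which is $C$-Lipschitz in this metric. By Stokes's theorem on $S\times[0,1]$,
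\[
\int_Sf^*\vol_N\ge V(S)-C\,\#\partial S
\]
for every cube $S$ of the tree.

By (I1), $V$ is comparable to one on every leaf. Hence $V(S)$, $\#S$, and $a(S)^n$ are all comparable. If a leaf lies $i\ge1$ generations below $S$, then
\[
a_*\le(L/M)^{i-1}a(S)\le M^{-(i-1)(1-\theta)}a(S).
\]
Thus $M^i\le Ca(S)^{2n/(2n-1)}$, and so
\[
\#\partial S\le Ca(S)^{2n(n-1)/(2n-1)}\le Ca(S)^{n-1/2}.
\]
For $a_*\le b\le a(Q_0)$, the maximal cubes $S$ of the tree with $a(S)<b$ tile $Q_0$ and have $a(S)\ge b/M$. If $b$ is large depending on $\eps$, they satisfy \eqref{eq:upd}, with constants independent of $Q_0$.

Finally, let $\ell(Q_0)\to\infty$, and apply a homothety and a translation taking a leaf at the center of $Q_0$ to $[0,1]^n$. The cubes $Q_0$ then exhaust $\R^n$. By (I3) and (I4), the $j$th ancestor of this leaf and its neighbors have $a\le LM^ja_*$, so there are only finitely many possibilities for the tree inside them. By a diagonal argument and the Arzel\`a--Ascoli theorem, we may pass to a limit of the triangulations, the tilings for $b=2^ja_*$, and the mappings. The inequalities \eqref{eq:upd} persist by the weak continuity of Jacobians. This completes the proof.
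\end{proof}

\section{Proof of Theorem \ref{th:branched}}

Let $N$ be as in Theorem \ref{th:branched}, with volume one and with the piecewise linear (PL) structure of a smooth triangulation. We use general position and regular neighborhoods as in \cite{RS}. By a \emph{branched cover} we mean a PL mapping $g\colon Y\to N$ of an oriented PL $n$-manifold which is injective and orientation preserving on each $n$-simplex of some triangulation. A circle in $Y$ is \emph{folded} if it is the core of a locally flat ribbon $\bS^1\times\bar\B^{n-2}\subset Y$ on which $g(\zeta,u)=g(\bar\zeta,u)$. Here $\zeta\mapsto\bar\zeta$ is a reflection of $\bS^1$.

\begin{lemma}\label{lem:surgery}
If $\Gamma$ is a folded circle for a branched cover $g\colon Y\to N$, then $g$ induces a branched cover $Y'\to N$, where $Y'$ is obtained from $Y$ by surgery on $\Gamma$.
\end{lemma}

\begin{proof}
Cut $Y$ along the ribbon. The result is PL homeomorphic to the complement of an open regular neighborhood of $\Gamma$. Its boundary is $\bS^1\times\bS^{n-2}$, where $\bS^{n-2}$ is the double of $\bar\B^{n-2}$. Identify $(\zeta,u)$ with $(\bar\zeta,u)$ on this boundary. An annulus with one boundary circle folded onto an interval is a disk, so a collar of the boundary becomes $\bar\B^2\times\bS^{n-2}$. The quotient $Y'$ is therefore obtained by surgery on $\Gamma$, and the orientation of $Y$ extends to it. The mapping $g$ descends to $Y'$ and is unchanged on each $n$-simplex.
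\end{proof}

\begin{lemma}\label{lem:fold}
Let $Y$ be connected and non-compact, $g\colon Y\to N$ a simplicial branched cover, and $\gamma$ a loop in $Y$. After an arbitrarily small perturbation of $g$ through branched covers, supported arbitrarily near finitely many points, $\gamma$ is freely homotopic to a folded circle.
\end{lemma}

\begin{proof}
Let $N^\circ$ be the complement of the $(n-2)$-skeleton of $N$. Over $N^\circ$ the mapping $g$ is a connected covering with infinite fibers. Near a point over an open $(n-2)$-simplex, it is the product of a planar winding map with the identity. We may assume $g\circ\gamma\subset N^\circ$. Let $x_0\in\gamma$ and $y:=g(x_0)$.

A \emph{lasso} is a loop in $N^\circ$ which runs from $y$ along a \emph{tail} to a small normal disk at an interior point $b$ of an $(n-2)$-simplex, goes once around $b$, and returns along the tail. Each of its lifts \emph{turns around} a point of $g^{-1}(b)$. Since $N$ is simply connected, lassos generate $\pi_1(N^\circ,y)$. Write $g\circ\gamma\simeq\omega_1\cdots\omega_l$ for lassos $\omega_i$ with distinct centers $b_i$. In the lift of this product from $x_0$, let the lift of $\omega_i$ turn around $p_i$.

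Let $F$ be the finite set of those $x\in g^{-1}(y)$ for which, for some $i$, the lift of $\omega_i$ from $x$ turns around $p_i$. We may take $l\ge1$, so that $x_0\in F$. The monodromy is transitive on the infinite fiber. Hence some lasso $\omega_0$, with a new center $b_0$, has a lift from a point $x\in F$ to a point $x'\notin F$. Let this lift turn around $p_0$.

For $i\ge1$, replace $g$ near $p_i$ by $g+\chi_ie_i$ in a product chart at $b_i$. Here $\chi_i$ is a PL function with small support and equal to one near $p_i$, and $e_i\neq0$ is a small vector in the normal disk. The new mapping is a branched cover with the same branch set, and now $p_i$ is mapped to $b_i+e_i$. Prolong the tail of $\omega_i$ to obtain a lasso $\omega_i'$ encircling $b_i+e_i$ but not $b_i$. The new lift of $\omega_i'$ from a point of $g^{-1}(y)$ is homotopic, with fixed end points, to the old lift of $\omega_i$ if the latter turns around $p_i$. Otherwise it is a null-homotopic loop.

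In particular, $F$ is a single orbit under the loops $\omega_i'$. Conjugating $\omega_1'\cdots\omega_l'$, we find a word $\beta$ in these loops whose lift from $x$ is a loop freely homotopic to $\gamma$. The lift of $\beta$ from $x'$ is a null-homotopic loop.

Let $\alpha$ be the tail of $\omega_0$ prolonged to $b_0$, and $\alpha'$ a nearby path from $y$ to a nearby point $b_0'$ of the same $(n-2)$-simplex. The lifts of $\alpha$ from $x$ and $x'$ both end at $p_0$, and those of $\alpha'$ both end at a point $p_0'$ near $p_0$. Thus $\alpha^{-1}\beta\alpha'$ has two lifts from $p_0$ to $p_0'$, which together form a loop freely homotopic to $\gamma$. By general position, perturb $\alpha^{-1}\beta\alpha'$ to an embedded arc whose interior avoids the branch values. The two lifts then form an embedded circle. Thicken the arc to a thin band $[0,1]\times\bar\B^{n-2}$ whose ends lie in the $(n-2)$-simplex. The two lifts of this band form the required ribbon.
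\end{proof}

A subdivision of $T$, or a PL mapping, is of \emph{finite type} if its restrictions to the simplices of $T$, identified with standard simplices, belong to a finite list. We use the same term for other PL data, and on other triangulations of bounded valence. Since $T$ has bounded valence, for each $R$ its simplices can be colored with finitely many colors so that simplices of the same color are at combinatorial distance greater than $R$. We keep constructions of finite type by making the same choices for isomorphic colored configurations.

\begin{proof}[Proof of Theorem \ref{th:branched}]
It suffices to find a branched cover $\R^n\to N$ of finite type. Indeed, since $T$ is admissible, such a mapping has only finitely many linear parts up to precomposition with similarities, and all of them have positive determinant. Let $f$ be the given mapping.

\emph{General position.} Apply simplicial approximation, and then general position over successive skeleta. After a subdivision of finite type, we may assume that $f$ is of finite type and embeds each simplex of $T$, and that the union of the simplices meeting any given simplex is mapped into a PL chart. The homotopy used is uniformly Lipschitz in the metric with unit simplices. It changes $\int_Sf^*\vol_N$ by at most $C\,\#\partial S$, so $f$ still has uniformly positive degree. Call an $n$-simplex \emph{positive} or \emph{negative} according to the sign of $J_f$ on it.

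For an $n$-simplex $\sigma$, let $\chi_\sigma$ be the simplexwise linear function equal to one at the vertices of $\sigma$ and zero at all other vertices. Divide the $n$-simplices into $q$ classes so that these functions have disjoint supports within each class. Treating one class after another, we will replace $f$ by $f+\chi_\sigma e_\sigma$ in the chosen charts. If the vectors $e_\sigma$ are small, each simplex is still embedded with the same sign. The Lipschitz constants and the number of linear pieces on a simplex stay bounded independently of these vectors.

Any two generic points of $N$ are joined by a generic polygonal path with a bounded number of segments. This path meets $f|\partial S$ at most $C\,\#\partial S$ times. Since $\int_Sf^*\vol_N$ is the mean of $y\mapsto\deg(f,S,y)$, every such perturbation satisfies
\[
\deg(f,S,y)\ge c_0\,\#S-C\,\#\partial S
\]
for generic $y$ and for the cubes $S$ in \eqref{eq:upd}. These cubes have $\#S\ge1/\eps$. Fix a tiling with $\eps$ so small that the right-hand side is at least $nq+n2^n+3^n$.

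Now choose the vectors. A generic translation of $f(\partial\sigma)$ meets a given polyhedron in a set of smaller dimension. Hence, for the first class, we can arrange that no $n+1$ of the sets $f(\partial\sigma)$, with $\sigma$ in this class and in the same tile, have a common point. This property is stable, so we can arrange it for all the classes by using successively smaller vectors. The result is of finite type, and each $y\in N$ lies in $f(\partial\sigma)$ for at most $nq$ simplices $\sigma$ of any tile $S$.

Let $n_+(y)$ be the number of positive $\sigma\subset S$ with $y\in f(\operatorname{int}\sigma)$, and $n_-(y)$ the number of negative $\sigma\subset S$ with $y\in f(\sigma)$. Comparing with a generic point near $y$, we get
\begin{equation}\label{eq:excess}
n_+(y)-n_-(y)\ge n2^n+3^n\quad\text{for every }y\in N .
\end{equation}

\emph{Matching.} We divide the negative simplices of $S$ into convex $n$-cells $\tau$ and choose pairwise disjoint closed balls $\tau'$, each in the interior of a positive simplex of $S$, with $f(\tau')=f(\tau)$. Enumerate the negative simplices as $\sigma_1,\sigma_2,\dots$. The cells of $\sigma_j$ will be cut out by a fine cubical grid. Let $G_j$ be the image under $f$ of the part of $\sigma_j$ lying in the grid hyperplanes. Translating each grid generically, we ensure that any $i$ of the sets $G_j$ meet in dimension at most $n-i$. In particular, no point lies in more than $n$ of them.

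Suppose $\sigma_1,\dots,\sigma_{j-1}$ have been treated. For $i<j$, a point $y$ has at most $2^n$ preimages in the balls chosen for $\sigma_i$. It has at most one if $y\notin G_i$, and none if $y\notin f(\sigma_i)$. By \eqref{eq:excess}, every $y$ still has at least $3^n$ preimages in interiors of positive simplices of $S$ and outside the balls already chosen. These preimages persist near $y$. By compactness, if the grid for $\sigma_j$ is fine enough, then for each of its cells $\tau$ there are at least $3^n$ positive simplices whose interiors contain a copy of $f(\tau)$ disjoint from the earlier balls. A cell meets at most $3^n-1$ other cells, so we can choose different positive simplices for intersecting cells. Disjoint cells of $\sigma_j$ have disjoint images. Thus the new balls are pairwise disjoint, and the induction continues. We do this in every tile, with data of finite type.

\emph{Cancellation.} Remove the interiors of all the cells $\tau$ and balls $\tau'$ from $\R^n$, and glue $\partial\tau$ to $\partial\tau'$ by $(f|\tau')^{-1}\circ f$. Let $Y$ be the resulting space. The balls $\tau'$ have pairwise disjoint outer collars. Identifying each of these with an inner collar of $\tau$, we see that $Y$ is obtained from $\R^n$ by removing disjoint balls in pairs and gluing the boundary spheres of each pair with opposite orientations. So $Y$ is a connected oriented PL manifold, namely $\R^n$ with a family of handles $\bS^{n-1}\times[0,1]$. Each handle is attached within one tile. No negative simplex remains, so $f$ induces a branched cover $g\colon Y\to N$ of finite type. Only finitely many images of linear pieces occur. Subdividing $N$ accordingly and pulling the subdivision back, we make $g$ simplicial.

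\emph{Removing the handles.} For each handle, choose a simple closed curve $\gamma$ in its tile which runs once over this handle and misses the others. We take these curves pairwise disjoint. For each $\gamma$, choose the lassos $\omega_0,\dots,\omega_l$ as in the proof of Lemma \ref{lem:fold}, all with respect to the same unperturbed $g$. Since $g$ is of finite type and $\pi_1(N^\circ)$ is finitely generated, these data may be taken from a finite list. All the lifts and homotopies used in that proof then lie within a fixed combinatorial distance $R$ of $\gamma$.

Color the handles with finitely many colors so that handles of the same color have the same data and their curves are at distance greater than $10R$. By general position, the lassos of different colors, together with their normal disks, may be taken disjoint in $N$. If the perturbations are small and the bands are thin, the constructions of Lemma \ref{lem:fold} for different handles do not interfere. Performing them simultaneously, we obtain a branched cover of finite type and folded circles $\Gamma\simeq\gamma$ with pairwise disjoint ribbons. Lemma \ref{lem:surgery} gives a branched cover $g'\colon Y'\to N$ of finite type, where $Y'$ results from surgery on all the circles $\Gamma$.

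It remains to identify $Y'$. Since $n\ge4$, general position turns the homotopy from $\Gamma$ to $\gamma$ into an ambient PL isotopy, supported within distance $2R$ of $\gamma$ and away from the circles belonging to the other handles. Treating one color after another, we obtain a PL homeomorphism of $Y$ of finite type taking every $\Gamma$ to its $\gamma$. A regular neighborhood of the union of $\gamma$ and its handle is a copy of $\bS^1\times\bS^{n-1}$ with a ball removed. Surgery on $\gamma$, with either framing, turns it into a ball, and thus cancels the handle \cite[Chapter 6]{RS}. Hence there is an orientation preserving PL homeomorphism $\R^n\to Y'$ of finite type. Its composition with $g'$ is the required branched cover. This completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGM} A.~Berdnikov, L.~Guth, and F.~Manin, \emph{Degrees of maps and multiscale geometry}, Forum Math. Pi \textbf{12} (2024), e2.

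\bibitem{BM} A.~Berdnikov and F.~Manin, \emph{Scalable spaces}, Invent. Math. \textbf{229} (2022), 1055--1100.

\bibitem{BH} M.~Bonk and J.~Heinonen, \emph{Quasiregular mappings and cohomology}, Acta Math. \textbf{186} (2001), 219--238.

\bibitem{Ed} A.~L. Edmonds, \emph{Deformation of maps to branched coverings in dimension three}, Math. Ann. \textbf{245} (1979), 273--279.

\bibitem{Ep} D.~B.~A. Epstein, \emph{The degree of a map}, Proc. London Math. Soc. (3) \textbf{16} (1966), 369--383.

\bibitem{FHT} Y.~F\'elix, S.~Halperin, and J.-C. Thomas, \emph{Rational homotopy theory}, Grad. Texts in Math. 205, Springer, 2001.

\bibitem{Gr1} M.~Gromov, \emph{Hyperbolic manifolds, groups and actions}, in: Riemann surfaces and related topics, Ann. of Math. Stud. 97, Princeton Univ. Press, 1981, 183--213.

\bibitem{Gr2} M.~Gromov, \emph{Metric structures for Riemannian and non-Riemannian spaces}, Progr. Math. 152, Birkh\"auser, 1999.

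\bibitem{HP} S.~Heikkil\"a and P.~Pankka, \emph{De Rham algebras of closed quasiregularly elliptic manifolds are Euclidean}, Ann. of Math. (2) \textbf{201} (2025), 459--488.

\bibitem{Ma} F.~Manin, \emph{Plato's cave and differential forms}, Geom. Topol. \textbf{23} (2019), 3141--3202.

\bibitem{MP} F.~Manin and E.~Prywes, \emph{On elliptic and quasiregularly elliptic manifolds}, arXiv:2410.19121.

\bibitem{MSZ} A.~Milivojevi\'c, J.~Stelzig, and L.~Zoller, \emph{Formality is preserved under domination}, preprint, 2023.

\bibitem{OP} Y.~Okuyama and P.~Pankka, \emph{Rescaling principle for isolated essential singularities of quasiregular mappings}, Proc. Amer. Math. Soc. \textbf{143} (2015), 2043--2050.

\bibitem{PZ} R.~Piergallini and D.~Zuddas, \emph{Branched coverings of $CP^2$ and other basic 4-manifolds}, Bull. Lond. Math. Soc. \textbf{53} (2021), 825--842.

\bibitem{Pr} E.~Prywes, \emph{A bound on the cohomology of quasiregularly elliptic manifolds}, Ann. of Math. (2) \textbf{189} (2019), 863--883.

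\bibitem{Ri} S.~Rickman, \emph{Simply connected quasiregularly elliptic 4-manifolds}, Ann. Acad. Sci. Fenn. Math. \textbf{31} (2006), 97--110.

\bibitem{RS} C.~P. Rourke and B.~J. Sanderson, \emph{Introduction to piecewise-linear topology}, Springer, 1972.

\bibitem{Su} D.~Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{47} (1977), 269--331.

\bibitem{Wh} H.~Whitney, \emph{Geometric integration theory}, Princeton Univ. Press, 1957.

\end{thebibliography}

\end{document}
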